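\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\bM}{\mathbf M}
\newcommand{\bB}{\mathbf B}
\newcommand{\bT}{\mathbf T}
\newcommand{\bg}{\mathbf g}
\newcommand{\vare}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}

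\title[Blow-up for critical fractional KdV and capillary Whitham]
{Finite time blow-up for the critical fractional KdV equation\\ and for the Whitham equation with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that smooth solutions of the mass critical fractional KdV equation
$\partial_tu+\partial_x(u^2-|D|^{1/2}u)=0$ can blow up in finite time, and that the same is true for the Whitham equation with any positive surface tension. For both equations, blow-up had been predicted by numerical simulations.

For every $\nu>2$, we construct solutions in $H^\infty$ that concentrate the ground state at the scale $(T-t)^\nu$ while it travels to infinity. Apart from the endpoint $\nu=2$, this is the whole range of exponents compatible with infinite point blow-up. The mass can be taken arbitrarily close to that of the ground state.

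The equations are quasilinear, so estimates in the energy space are not enough. We build an approximate solution to all orders, and we prove a bound with polynomial loss for the linearized flow. The only spectral information used is the variational characterization and nondegeneracy of the ground state.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Presentation of the problem}
This paper is about the formation of singularities for real solutions of
\begin{equation}\label{eq}
\partial_tu+\partial_x\big(u^2-m(D)u\big)=0,\qquad (t,x)\in[0,T)\times\RR,\qquad D=-i\partial_x .
\end{equation}
There are two main examples:
\begin{equation}\label{examples}
m(\xi)=|\xi|^{1/2}\qquad\text{and}\qquad m(\xi)=\Big((\xi^2+\beta^{-1})\frac{\tanh\xi}{\xi}\Big)^{1/2},\quad\beta>0 .
\end{equation}
The first one is the mass critical member of the family of fractional KdV equations $m(\xi)=|\xi|^\alpha$. This family also contains the KdV equation ($\alpha=2$) and the Benjamin--Ono equation ($\alpha=1$). For the second one, $v(t,x)=-\frac43\sqrt\beta\,u(\sqrt\beta\,t,-x)$ solves
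\[
\partial_tv+\Big((1+\beta D^2)\frac{\tanh D}{D}\Big)^{1/2}\partial_xv+\frac32v\partial_xv=0 .
\]
This is the Whitham equation with surface tension, a model for water waves that keeps the exact linear dispersion relation.

We treat both cases together. We assume that $m(\xi)=|\xi|^{1/2}+r(\xi)$, where $r$ is real, even, continuous, smooth away from $0$, and satisfies, for all $k\ge0$ and $\xi\ne0$,
\begin{equation}\label{hyp}
|(\xi\partial_\xi)^kr(\xi)|\le C_k\jp\xi^{-1},\qquad |(\xi\partial_\xi)^k(r(\xi)-r(0))|\le C_k|\xi|^{1/2}.
\end{equation}
Both symbols in \eqref{examples} satisfy \eqref{hyp}.

Since $\partial_xm(D)$ is skew-adjoint, the classical energy method shows that \eqref{eq} is locally well-posed in $H^k$ for $k\geq2$, in both time directions (see \cite{ABFS,LPS}). A solution with data in $H^\infty=\bigcap_kH^k$ stays in $H^\infty$ as long as its $H^2$ norm is bounded. It conserves the mass and the energy
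\[
M(u)=\int u^2,\qquad E(u)=\frac12\int u\,m(D)u-\frac13\int u^3 .
\]
When $r=0$, the scaling $u\mapsto\lambda^{-1/2}u(\lambda^{-3/2}t,\lambda^{-1}x)$ preserves the equation and the mass, and there are solitons $\lambda^{-1/2}Q(\lambda^{-1}(x-\lambda^{-1/2}t))$. Here $Q$ is the even positive ground state of
\begin{equation}\label{eqQ}
|D|^{1/2}Q+Q=Q^2 ,
\end{equation}
whose uniqueness and nondegeneracy are due to Frank and Lenzmann \cite{FL}. It is an optimizer of
\begin{equation}\label{GN}
\frac13\int|\phi|^3\le\frac12\,\frac{\|\phi\|_{L^2}}{\|Q\|_{L^2}}\,\big\||D|^{1/4}\phi\big\|_{L^2}^2 .
\end{equation}
Since $r$ is bounded, it follows that any solution of \eqref{eq} with $M(u)<M(Q)$ stays bounded in the energy space $H^{1/4}$.

It has been an open question whether a smooth solution can blow up. On the basis of simulations, Klein and Saut \cite{KS} conjectured that blow-up occurs for the fractional KdV equation when $0<\alpha\le\frac12$, by concentration of $Q$ if $\alpha=\frac12$. Klein, Linares, Pilod and Saut \cite{KLPS} made the corresponding prediction for the Whitham equation with surface tension. The rigorous results known to us concern other ranges. Solutions are global for $\alpha>\frac67$ \cite{MPV}. Wave breaking is known for negative $\alpha$ and for the Whitham equation without surface tension \cite{CCG,Hur,OP}; in those cases the dispersive term has order less than one, and the Burgers term dominates at high frequency. To our knowledge, no blow-up solution was known for any $\alpha>0$, or for any $\beta>0$.

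\subsection{Main result}
A soliton at scale $\lambda$ moves with speed $\lambda^{-1/2}$. If $\lambda(t)\approx(T-t)^\nu$, it therefore reaches infinity at time $T$ exactly when $\nu\ge2$. We show that every $\nu>2$ occurs.

\begin{theorem}\label{thm}
Assume \eqref{hyp}. Let $\nu>2$ and $p=\frac{2\nu}{\nu-2}$. Let $u^*$ be a smooth real function such that $|\partial_x^ku^*|\le C_k\jp x^{-2-k}$ for all $k\ge0$, and
\begin{equation}\label{tail}
u^*(x)=\frac p4\Big(\int Q\Big)\,x^{-1-\frac p2}\qquad\text{for all large }x>0 .
\end{equation}
Then there exist $T>0$ and a solution $u\in C([0,T),H^\infty)$ of \eqref{eq} of the form
\[
u(t,x)=\frac1{\lambda(t)^{1/2}}\,Q\Big(\frac{x-\sigma(t)}{\lambda(t)}\Big)+u^*(x)+\tilde\vare(t,x),
\]
where, as $t\uparrow T$,
\[
\lambda(t)\sim\Big(\frac{2(T-t)}{\nu-2}\Big)^{\nu},\qquad
\sigma(t)\sim\Big(\frac{2(T-t)}{\nu-2}\Big)^{1-\frac\nu2},\qquad
\|\tilde\vare(t)\|_{H^{1/4}}+\|\tilde\vare(t)\|_{L^\infty}\to0 .
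\]
In particular, $u$ blows up at time $T$, with
\[
\|u(t)\|_{L^\infty}\approx(T-t)^{-\nu/2},\qquad\|u(t)\|_{H^{1/4}}\approx(T-t)^{-\nu/4}.
\]
Moreover, $M(u)=M(Q)+M(u^*)$ and $E(u)=E(u^*)$.
\end{theorem}

The function $u^*$ is arbitrary on any bounded set, so its mass can be as small as we wish.

\begin{corollary}
For each of the symbols \eqref{examples} and each $\epsilon>0$, there is $u_0\in H^\infty$ with $M(u_0)<M(Q)+\epsilon$ whose solution blows up in finite time, both in $L^\infty$ and in $H^{1/4}$. Thus $M(Q)$ is the exact mass threshold for boundedness of smooth solutions in the energy space.
\end{corollary}

Choosing $E(u^*)<0$ also gives blow-up solutions with negative energy. We do not prove that all such solutions blow up, and we do not address stability. The rates in Theorem~\ref{thm} are forced by the tail \eqref{tail}, and they are not expected to be those observed in simulations with localized data. The supercritical range $0<\alpha<\frac12$ is not covered.

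\subsection{Some related results for other dispersive models}
For the quintic, mass critical gKdV equation, blow-up was established by Merle \cite{Me01} and by Martel and Merle \cite{MM02}, and the stable regime was described by Martel, Merle and Rapha\"el \cite{MMR1}. These authors also discovered in \cite{MMR3} that a power tail placed ahead of the soliton dictates the blow-up rate. Manatova \cite{Man} extended this to the remaining infinite point exponents $\frac12<\nu<1$. Her paper is the starting point of the present one, and the mechanism behind Theorem~\ref{thm} is that of \cite{MMR3,Man}. Martel and Pilod \cite{MP26} obtained finite point blow-up by prescribing the residue, as we do here; see also \cite{JLR} for wave maps. For the Zakharov--Kuznetsov equation, see \cite{ZK}.

Less is known for nonlocal dispersion. Kenig, Martel and Robbiano \cite{KMR} proved blow-up in finite or infinite time for critical equations close to the quintic gKdV equation. Martel and Pilod \cite{MP17} constructed a minimal mass blow-up solution of the modified Benjamin--Ono equation.

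These dispersive equations are all well-posed in their energy space. For \eqref{eq} with $r=0$, the local theory of \cite{MPV} requires $H^s$ with $s>\frac78$, far above $H^{1/4}$. In addition, $Q$ is not explicit and decays only like $|x|^{-3/2}$, and we have no analogue of the virial coercivity on which \cite{MMR1,MMR3,Man} rely.

\subsection{Notation}
We write $\jp x=(1+x^2)^{1/2}$ and $(\phi_1,\phi_2)=\int\phi_1\phi_2$. The relation $A\approx B$ means $A\lesssim B\lesssim A$. Constants may depend on $m$, $\nu$ and $u^*$. We set
\[
I=\int Q,\qquad\Lambda\phi=\tfrac12\phi+y\phi',\qquad\cL=|D|^{1/2}+1-2Q,\qquad E'(u)=m(D)u-u^2 .
\]
For $\gamma\ge0$, $\cS_\gamma$ is the Fr\'echet space of smooth functions such that $|\phi^{(k)}(y)|\le C_k\jp y^{-\gamma-k}$ for all $k$. We fix a smooth even function $\chi$ with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Until the last step of the proof, the blow-up time is $t=0$ and we work with $t<0$.

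\subsection{Strategy of the proof}
There are four steps.

\smallskip\noindent\emph{1. The tail (Section \ref{S2}).}
We let $u^*$ evolve into a smooth background $f$. We use the position $\sigma$ of the soliton as evolution variable, with $dt=\mu\,d\sigma$ and $\mu=\lambda^{1/2}$. After the first correction to the profile is included, the energy is
\[
E(u)=E(u^*)-\tfrac12I^2\mu'(\sigma)-Iu^*(\sigma)+\text{smaller terms}.
\]
Conservation of energy thus suggests the law $\mu'=-2u^*/I$. By \eqref{tail}, it gives $\lambda=\sigma^{-p}$. Since $p>2$, the soliton reaches infinity in finite time.

\smallskip\noindent\emph{2. Approximate solution (Section \ref{S3}).}
To obtain a smooth solution, we need an error smaller than every power of $\lambda$. We improve the error repeatedly, by a transport equation away from the soliton and an elliptic equation near it. The solvability condition of the elliptic equation follows from the energy balance, which is restored at each step by correcting $\mu$. Combining a high order ansatz with an estimate that loses a fixed power is a strategy from \cite{KST}.

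\smallskip\noindent\emph{3. Energy estimates (Section \ref{S4}).}
We show that the linearized flow grows at most polynomially in the rescaled time. The functional combines the linearized energy with a virial correction, in the spirit of \cite{RS,MMR1,MP17}, and with the $L^1$ type functional of \cite{MM01}. Higher norms are controlled by a modified energy of the kind used in \cite{Kw}.

\smallskip\noindent\emph{4. Construction (Section \ref{S5}).}
We solve backwards from times tending to $0$ and pass to the limit, as in \cite{Me90}.

\section{The tail on the right-hand side}\label{S2}

We say that a symbol $n$ has \emph{order} $\gamma>0$ if $|(\xi\partial_\xi)^kn(\xi)|\le C_k|\xi|^\gamma$ for all $k\geq0$ and $\xi\neq0$. By \eqref{hyp}:
\begin{itemize}
\item $m-m(0)$ has order $\frac12$;
\item $r-r(0)$ has every order in $(0,\frac12]$;
\item $\xi r$ has every order in $(0,1]$.
\end{itemize}
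The following lemma handles the pointwise estimates of nonlocal terms. It is proved in Appendix~\ref{app}. We denote by $\Theta^*$ the Hardy--Littlewood maximal function of $\Theta$.

\begin{lemma}\label{mult}
Let $\delta:\RR\to(0,\infty)$ be $1$-Lipschitz. Let $\Theta>0$ be bounded and continuous, with $\Theta(x')\lesssim\Theta(x)$ for $|x'-x|\le\frac12\delta(x)$. Let $n$ have order $\gamma>0$. If $|\partial^k\phi|\lesssim_k\Theta\delta^{-k}$ for all $k$, then
\[
|\partial^kn(D)\phi|\lesssim_k\Theta^*\delta^{-\gamma-k}\quad\text{for all }k.
\]
Each constant in the conclusion depends on finitely many constants in the assumptions.
\end{lemma}

We call $\delta$ a \emph{scale}. For $\Theta=\jp x^{-\gamma}$, we have $\Theta^*\lesssim\Theta$ if $0\le\gamma<1$, and $\Theta^*\lesssim\jp x^{-1}$ if $\gamma>1$.

\begin{lemma}\label{lemtail}
There is $f\in C^\infty([-1,0],\cS_2)$ such that $f(0)=u^*$, $\partial_tf\in C^\infty([-1,0],\cS_{5/2})$, and $\partial_tf-\partial_xE'(f)$ vanishes to infinite order at $t=0$ as a function with values in $\cS_{5/2}$.
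\end{lemma}

\begin{proof}
By Lemma \ref{mult} with the scale $\jp x$, the operator $\partial_xm(D)=m(0)\partial_x+\partial_x(m-m(0))(D)$ is continuous from $\cS_2$ to $\cS_{5/2}$. Set $f_0=u^*$ and
\[
(j+1)f_{j+1}=\partial_x\Big(m(D)f_j-\sum_{i=0}^jf_if_{j-i}\Big).
\]
Then $f_j\in\cS_{5/2}$ for $j\ge1$. By Borel's lemma, there is $f\in u^*+C^\infty([-1,0],\cS_{5/2})$ with Taylor series $\sum f_jt^j$ at $t=0$. This function has the required properties.
\end{proof}

\section{Approximate solution around the soliton}\label{S3}

\subsection{Structure of the linearized operator}
We use the following results of \cite{FL}: $Q$ is an even positive optimizer of \eqref{GN}, it belongs to $H^{3/2}$, it satisfies $Q\lesssim\jp y^{-3/2}$, and the kernel of $\cL$ in $L^2$ is spanned by $Q'$. By \eqref{eqQ}, $Q\in H^\infty$.

\begin{lemma}\label{lemL}
The following properties hold.
\begin{enumerate}
\item $Q\in\cS_{3/2}$, $\cL\Lambda Q=-\frac12Q$, $(Q,\Lambda Q)=0$ and $\int\Lambda Q=-\frac I2$.
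\item There is $c>0$ such that, for all $\phi\in H^{1/4}$,
\begin{equation}\label{coer}
(\cL\phi,\phi)\ge c\|\phi\|_{H^{1/4}}^2-c^{-1}\big[(\phi,Q)^2+(\phi,Q')^2+(\phi,\Lambda Q)^2\big].
\end{equation}
\item There is a linear map $\cL^{-1}$, continuous on $\cS_\gamma$ for each $0\le\gamma<1$, such that
\[
\cL\cL^{-1}G=G-\|Q'\|_{L^2}^{-2}(G,Q')\,Q'.
\]
\item Let $\rho(y)=\int_{-\infty}^y\Lambda Q$. There is $P\in\cS_0$ such that
\[
\cL P=\rho,\qquad P'\in\cS_{3/2},\qquad P(-\infty)=0,\qquad (P,Q)=-\tfrac14I^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The bound $Q\in\cS_{3/2}$ and part (3) are proved in Appendix \ref{app}. The identity for $\cL\Lambda Q$ follows by differentiating the equation of $cQ(c^2y)$ at $c=1$. The other identities in (1) follow by integration by parts.

By \eqref{GN}, $Q$ minimizes the energy with $r=0$ at fixed mass, so $\cL\ge0$ on $Q^\perp$. If $\phi\perp Q$ and $(\cL\phi,\phi)=0$, then $\cL\phi\in\RR Q$, and hence $\phi\in\operatorname{span}(Q',\Lambda Q)$. Since multiplication by $Q$ is compact from $H^{1/4}$ to $L^2$, \eqref{coer} follows by the usual compactness argument.

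For (4), Lemma \ref{mult} gives $G=(\cL-1)\rho\in\cS_{1/2}$. Moreover, $(G,Q')=-(\rho,Q')=(\Lambda Q,Q)=0$. So $P=\rho-\cL^{-1}G$ has the first three properties, and
$(P,Q)=-2(\rho,\Lambda Q)=-(\int\Lambda Q)^2=-\frac14I^2$.
\end{proof}

\subsection{Classes of corrections and errors}
In the rest of this section, all functions are defined for $\sigma$ large enough. We set
\[
\ell=\sigma^{-p},\qquad L=\frac\sigma\ell,\qquad a_0=1+\frac p2,\qquad\kappa=\frac{p-2}{4p+4}\in\Big(0,\frac14\Big).
\]
We call a function $\mu(\sigma)$ \emph{admissible} if $\mu\gtrsim\ell^{1/2}$ and $|(\sigma\partial_\sigma)^j\mu|\lesssim_j\ell^{1/2}$ for all $j$. Given such a function, we define
\[
\lambda=\mu^2,\qquad y=\frac{x-\sigma}\lambda,\qquad Q_\lambda=\mu^{-1}Q(y),\qquad t=-\tau(\sigma),\qquad\tau(\sigma)=\int_\sigma^\infty\mu .
\]
In the variables $(\sigma,x)$, equation \eqref{eq} reads $\cE(u)=0$, where
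\[
\cE(u)=\partial_\sigma u-\mu\,\partial_xE'(u).
\]

The solution has two centers: $x=0$ for the background and $x=\sigma$ for the soliton. The scale and the vector field adapted to both are
\[
\delta=\min(\jp x,d),\quad\text{where }d=\ell+|x-\sigma|\approx\ell\jp y,\qquad\text{and}\qquad Z=\sigma\partial_\sigma+x\partial_x .
\]
For a weight $\Theta(\sigma,x)$, we write
\[
\phi=\cO(\Theta)\qquad\text{if}\qquad|Z^j\partial_x^k\phi|\lesssim_{j,k}\Theta\,\delta^{-k}\quad\text{for all }j,k\ge0 .
\]
Functions of $\sigma$ alone are included. We say \emph{with the scale $d$}, or \emph{with the scale $\jp x$}, when this holds with $\delta$ replaced by that larger function.

This notation is compatible with products, and $\partial_x\cO(\Theta)\subset\cO(\Theta/\delta)$. Since $[Z,n(D)]=-(\xi n')(D)$, Lemma \ref{mult} gives
\begin{equation}\label{nO}
n(D)\,\cO(\Theta)\subset\cO(\Theta^*\delta^{-\gamma})\qquad\text{if $n$ has order $\gamma$},
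\end{equation}
and the same holds with the other two scales. Since $\sigma\partial_\sigma\int\phi\,dx=\int(Z+1)\phi\,dx$, bounds of type $\cO$ may be integrated in $x$. Finally, $Zy=(1-\sigma\lambda'/\lambda)y$. So if $\phi\in\cS_\gamma$, then $\phi(y)=\cO(\jp y^{-\gamma})$ with the scale $d$.

We introduce two weights,
\[
\omega=\jp{x/\sigma}^{-3/4},\qquad\varpi=\ell^{-1}\jp y^{-1-\kappa}+\sigma^{-1}\omega ,
\]
and the classes of corrections and of errors,
\[
\cX^a=\cO(\sigma^{-a}\omega),\qquad\cY^a=\cO(\sigma^{-a}\varpi),\qquad a\ge a_0 .
\]
We have $\omega^*\lesssim\omega$, $\int\omega^2dx\lesssim\sigma$ and $\int\omega\varpi\,dx\lesssim1$. The choice of $\kappa$ gives
\begin{gather}
\ell^{1-\kappa}\le\sigma^{-a_0-\kappa},\label{w0}\\
\ell^{1/2}\delta^{-1}\omega+\sigma^{-1}\big(\jp y^{-1/2}+L^{-1/2}\big)\omega+L^{-1/4}\ell^{-1}\jp y^{-5/4}\lesssim\sigma^{-\kappa}\varpi .\label{w1}
\end{gather}
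For the first term of \eqref{w1}, use $\ell^{1/2}\le\sigma^{-1-\kappa}$ where $d\geq1$, and $\jp y^\kappa\lesssim\ell^{-\kappa}$ where $d\le1$. For the second term, distinguish $\jp y\le L^{1/2}$ from $\jp y\ge L^{1/2}$.

The \emph{central zone} is the region $|x-\sigma|\le\sigma/2$. There, $\delta\approx d$ and $\omega\approx1$. The cut-off $\chi_0=\chi(4(x-\sigma)/\sigma)$ is supported in this zone, and $\delta\gtrsim\jp x$ on the support of $1-\chi_0$. We also set
\[
\cK=\mu|D_x|^{1/2}-2Q(y),
\]
which is the operator $\cL-1$ in the variable $y$.

\begin{lemma}\label{lemK}
Let $h\in\cX^a$ and $W=Q_\lambda+\cO(1)$. Then
\begin{gather*}
\mu\,\partial_x\big(m(D)h-2Wh-h^2\big)\in\partial_x\cK h+\cY^{a+\kappa},\\
\chi_0\cK h=\cO(\sigma^{-a}\jp y^{-1/2}),\qquad\partial_x\big((1-\chi_0)\cK h\big)\in\cY^{a+\kappa}.
\end{gather*}
In particular, $\partial_x\cK h\in\cY^a$.
\end{lemma}

\begin{proof}
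The difference in the first line is $\mu\partial_x(r(D)h-2(W-Q_\lambda)h-h^2)$. By \eqref{nO} with $n=\xi r$ and $\gamma=1$, it is $\cO(\sigma^{-a}\ell^{1/2}\delta^{-1}\omega)$, so \eqref{w1} applies.

By \eqref{nO} and the bound $Q(y)\lesssim(\ell/\delta)^{1/2}$, we have $\cK h=\cO(\sigma^{-a}\omega(\ell/\delta)^{1/2})$. This gives the bound in the central zone. On the support of $1-\chi_0$ we have $\delta\gtrsim1$, and \eqref{w1} applies again.
\end{proof}

\begin{lemma}\label{lemT}
If $F\in\cY^a$, then $h(\sigma,x)=\int_\sigma^\infty F(\sigma',x)\,d\sigma'$ belongs to $\cX^a$.
\end{lemma}

\begin{proof}
If $\sigma'\notin[x/2,2x]$, then $\varpi(\sigma',x)\lesssim\omega(\sigma',x)/\sigma'$. Moreover, $\omega(\sigma',x)\le(\sigma'/\sigma)^{3/4}\omega(\sigma,x)$ for $\sigma'\ge\sigma$. The interval $[x/2,2x]$ contributes only if $x\ge\sigma/2$, and its contribution is $O(x^{-a})$. Since $a>\frac34$, we get $|h|\lesssim\sigma^{-a}\omega$. The identity $Zh=\int_\sigma^\infty(Z+1)F\,d\sigma'$ gives the same bound for $Z^jh$.

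We turn to derivatives in $x$. If $x\le\sigma/2$, then $\delta(\sigma',x)\approx\jp x$ for all $\sigma'\ge\sigma$, and we differentiate under the integral. If $x\ge\sig ma/2$, we use
\[
\partial_xh=x^{-1}(Zh+\sigma F),\qquad x^{-1}\lesssim\delta^{-1},\qquad\sigma x^{-1}\varpi\lesssim\omega\delta^{-1},
\]
and we argue by induction on the number of derivatives.
\end{proof}

\subsection{The first approximate solution}
From now on, $f$ stands for $f(-\tau(\sigma),x)$. Lemmas \ref{mult} and \ref{lemtail} give, with the scale $\jp x$,
\begin{equation}\label{f1}
\begin{gathered}
f=\cO(\jp x^{-2}),\qquad r(D)f,\ E'(f)=\cO(\jp x^{-3/2}),\\
\cE(f)=\cO(\sigma^{-N}\jp x^{-5/2})\quad\text{for all }N.
\end{gathered}
\end{equation}
They also give $f-u^*=\cO(\sigma^{1-p/2}\jp x^{-5/2})$. Therefore, in the central zone,
\begin{equation}\label{f2}
f-u^*(\sigma)=\cO\big(\sigma^{-a_0}(L^{-1}\jp y+\sigma^{-1/2})\big).
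\end{equation}

Fix a smooth function $\zeta$ equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[\frac34,\infty)$. Define
\[
g_\mu=A\,P(y)-4u^*(\sigma)\Lambda Q(y),\qquad A(\sigma,x)=-2\mu'(x)\,\zeta(x/\sigma).
\]
Then $g_\mu\in\cX^{a_0}$. The derivative $\mu'$ is evaluated at $x$, not at $\sigma$. This makes the part of $g_\mu$ lying ahead of the soliton stationary at main order. For $g\in\cX^{a_0+\kappa}$, we set
\[
W[\mu,g]=Q_\lambda+f+g_\mu+g,\qquad\cH[\mu,g]=E(W[\mu,g])-E(f),
\]
and we define $\cR[\mu,g]$ by
\begin{equation}\label{defR}
\cH[\mu,g]=-\tfrac12I^2\mu'(\sigma)-Iu^*(\sigma)+\cR[\mu,g].
\end{equation}

\begin{lemma}\label{lemfirst}
Let $\mu$ be admissible, $g\in\cX^{a_0+\kappa}$ and $a\ge a_0+\kappa$.
\begin{enumerate}
\item $\cE(W[\mu,0])\in\cY^{a_0+\kappa}$.
\item $\cR[\mu,g]=\cO(\sigma^{-a_0-\kappa})$.
\item If $h\in\cX^a$, then $\cR[\mu,g+h]-\cR[\mu,g]=\cO(\sigma^{-a})$.
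\item If $\tilde\mu(\sigma)=\cO(\sigma^{1-a})$, then replacing $\mu$ by $\mu+\tilde\mu$ changes $\cE(W[\mu,g])$ by an element of $\cY^{a+\kappa}$, and changes $\cR[\mu,g]$ by $\cO(\sigma^{-a-\kappa})$. Here the operator $\cE$ and the function $\tau$ are changed together with $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Proof of (1).} We write $\equiv$ for equality modulo $\cY^{a_0+\kappa}$. By \eqref{eqQ}, \eqref{f1} and Lemma \ref{lemK},
\begin{equation}\label{E0}
\cE(W[\mu,0])\equiv-2\mu'(\sigma)\lambda^{-1}\Lambda Q-\partial_xr(D)[Q(y)]+2\partial_x(Q(y)f)+\partial_\sigma g_\mu-\partial_x\cK g_\mu .
\end{equation}
By \eqref{nO} with the scale $d$ and $\gamma=\kappa$, the second term is $\cO(\ell^{-\kappa}\jp y^{-1-\kappa})$. It is $\equiv0$ by \eqref{w0}.

For the third term, we use \eqref{f2} in the central zone. Outside this zone, $\partial_x(Q(y)(f-u^*(\sigma)))=\cO(L^{-3/2}\omega)$. Hence
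\[
2\partial_x(Q(y)f)\equiv2u^*(\sigma)\lambda^{-1}Q' .
\]

Next, let $A_0=A(\sigma,\sigma)=-2\mu'(\sigma)$. With the scale $d$,
\[
A-A_0=\cO\big(\sigma^{-a_0}\min(1,\jp y/L)\big),\qquad\partial_y\big((A-A_0)P\big)=\cO\big(\sigma^{-a_0}L^{-1/4}\jp y^{-3/4}\big).
\]
By \eqref{nO} and \eqref{w1}, it follows that $\partial_x\cK((A-A_0)P)\equiv0$ and $(A-A_0)\lambda^{-1}P'\equiv0$. We also have
\[
\partial_\sigma(AP)=(\partial_\sigma A)P-A\lambda^{-1}P'-A\lambda^{-1}\lambda'\,yP' .
\]
The function $\partial_\sigma A$ is supported in $\sigma/2\le x\le3\sigma/4$, where $P=\cO(L^{-1/2})$. Moreover, $yP'\in\cS_{1/2}$. So the first and last terms are $\equiv0$ by \eqref{w1}. In the same way, $\partial_\sigma(u^*(\sigma)\Lambda Q)\equiv-u^*(\sigma)\lambda^{-1}(\Lambda Q)'$. Altogether,
\[
\partial_\sigma g_\mu-\partial_x\cK g_\mu\equiv-\lambda^{-1}\partial_y\cL\big(A_0P-4u^*(\sigma)\Lambda Q\big)=\lambda^{-1}\big(2\mu'(\sigma)\Lambda Q-2u^*(\sigma)Q'\big).
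\]
The main terms in \eqref{E0} cancel, which proves (1).

\smallskip\emph{Proof of (2) and (3).} Let $\bg=g_\mu+g$. We have $E'(Q_\lambda)=-\lambda^{-1}Q(y)+r(D)Q_\lambda$. The energy of $Q$ vanishes when $r=0$, so
\begin{align*}
\cH={}&-\int Q(y)(f+\bg)\,dy+\tfrac12(r(D)Q_\lambda,Q_\lambda)+(Q_\lambda,r(D)(f+\bg))-\int Q_\lambda(f+\bg)^2\\
&+(E'(f),\bg)+\tfrac12(m(D)\bg,\bg)-\int f\bg^2-\tfrac13\int\bg^3 .
\end{align*}
Only the first integral is taken in the variable $y$. We estimate the terms in order.
\begin{itemize}
\item By \eqref{f1} and \eqref{f2}, $\int Qf\,dy=Iu^*(\sigma)+\cO(\sigma^{-a_0-1/2})$. By the bound on $A-A_0$ and Lemma \ref{lemL}, $\int Qg_\mu\,dy=\frac12I^2\mu'+\cO(\sigma^{-a_0}L^{-1/2})$. Also, $\int Qg\,dy=\cO(\sigma^{-a_0-\kappa})$.
\item By Plancherel's theorem and \eqref{hyp}, $(r(D)Q_\lambda,Q_\lambda)=\cO(\ell^{1-\kappa})$, and \eqref{w0} applies.
\item By \eqref{f1}, $(Q_\lambda,r(D)f)=\cO(\ell^{1/2}\sigma^{-3/2})=\cO(\sigma^{-a_0-1/2})$. By \eqref{nO} with $n=r-r(0)$ and $\gamma=\frac14$, we have $r(D)\bg=\cO(\sigma^{-a_0}\ell^{-1/4})$. So $(Q_\lambda,r(D)\bg)=\cO(\sigma^{-a_0}\ell^{1/4})$.
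\item Separating the central zone from its complement, $\int Q_\lambda(f+\bg)^2=\cO(\ell^{1/2}\sigma^{-2a_0}+\ell\sigma^{-3/2})$.
\item By \eqref{f1}, $(E'(f),g)=\cO(\sigma^{-a_0-\kappa})$. Since $g_\mu=\cO(\sigma^{-a_0}L^{-3/2})$ for $x\le\sigma/2$, we have $(E'(f),g_\mu)=\cO(\sigma^{-a_0-1/2})$.
\item Since $m(D)\bg=\cO(\sigma^{-a_0}\omega(1+\delta^{-1/2}))$, the last three terms are $\cO(\sigma^{1-2a_0})$.
\end{itemize}
This proves (2). The terms of $\cR$ are polynomial in $g$ and their estimates are multilinear. Replacing one factor $g$ by $h$ gains $\sigma^{a_0+\kappa-a}$, which proves (3).

\smallskip\emph{Proof of (4).} Use the admissible functions $\mu_\vartheta=\mu+\vartheta\tilde\mu$, $0\le\vartheta\le1$, and let $Z'=\sigma^{a-a_0}\partial_\vartheta$. The parameter $\vartheta$ enters only through $\mu_\vartheta$, $\tau$, $y$ and $A$. We have
\[
Z'\mu_\vartheta=\cO(\ell^{1/2}),\qquad Z'\tau=\cO(\sigma^{1-p/2}),\qquad Z'y=-2\mu_\vartheta^{-1}(Z'\mu_\vartheta)\,y .
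\]
Since $x\geq\sigma/2$ on the support of $A$, the functions $Z'A$ and $Z'\partial_\sigma A$ satisfy the same bounds as $A$ and $\partial_\sigma A$. Thus $Z'$, like $Z$, preserves the bounds on each factor used in Lemma \ref{lemK} and in the proofs of (1) and (2). It also commutes with $\partial_x$ and with Fourier multipliers in $x$.

The cancellation in \eqref{E0} holds for every $\vartheta$. Hence $Z'\cE(W[\mu_\vartheta,0])\in\cY^{a_0+\kappa}$ and $Z'\cR[\mu_\vartheta,g]=\cO(\sigma^{-a_0-\kappa})$, uniformly in $\vartheta$. Finally,
\[
\cE(W[\mu_\vartheta,g])-\cE(W[\mu_\vartheta,0])=\partial_\sigma g-\mu_\vartheta\partial_x\big(m(D)g-2W[\mu_\vartheta,0]g-g^2\big).
\]
The first term does not depend on $\vartheta$. By Lemma \ref{lemK}, the second term and its image by $Z'$ belong to $\cY^{a_0+\kappa}$. Integrating in $\vartheta$ gives (4).
\end{proof}

\subsection{Approximate solution to all orders}

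\begin{proposition}\label{approx}
There exist $\mu=\ell^{1/2}(1+\cO(\sigma^{-\kappa}))$ and $g\in\cX^{a_0+\kappa}$ such that $W=W[\mu,g]$ satisfies
\[
\|\cE(W)\|_{H^k}\lesssim_{k,N}\sigma^{-N}\qquad\text{for all }k,N .
\]
\end{proposition}

\begin{proof}
Consider the property
\begin{equation}\tag{$\mathrm P_a$}\label{Pa}
\cE(W[\mu,g])\in\cY^a\qquad\text{and}\qquad\cH[\mu,g]=\cO(\sigma^{-a}).
\end{equation}
By Lemma \ref{lemfirst}, \eqref{defR} and \eqref{tail}, it holds for $\mu=\ell^{1/2}$, $g=0$ and $a=a_0+\kappa$. Assume \eqref{Pa} for some $a\ge a_0+\kappa$. We construct $h\in\cX^a$ and $\tilde\mu=\cO(\sigma^{1-a})$ such that $(\mu+\tilde\mu,g+h)$ satisfies $(\mathrm P_{a+\kappa})$.

\smallskip\emph{Step 1. Transport and elliptic corrections.} Let $F=\cE(W[\mu,g])$ and $h_1=\int_\sigma^\infty F\,d\sigma'$. Then $\partial_\sigma h_1=-F$, and $h_1\in\cX^a$ by Lemma \ref{lemT}.

Let $G=\chi_0\cK h_1$, viewed as a function of $(\sigma,y)$. It is supported in $|y|\lesssim L$. By Lemma \ref{lemK}, $G$ and all its derivatives with respect to $\sigma\partial_\sigma$ at fixed $y$ are $O(\sigma^{-a})$ in $\cS_{1/2}$. They are therefore also $O(\sigma^{-a}L^{1/4})$ in $\cS_{3/4}$. Set $h_2=-\cL^{-1}G$. Using Lemma \ref{lemL}(3) in both spaces, we get, with the scale $d$,
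\[
h_2=\cO\big(\sigma^{-a}(\jp y^{-1/2}+L^{-1/2})\,\omega\big).
\]
In particular, $h_2\in\cX^a$. The function $(\partial_\sigma+\partial_x)h_2$ is a combination of $\partial_\sigma h_2$ at fixed $y$ and of $\lambda^{-1}\lambda'y\partial_yh_2$. So it belongs to $\cY^{a+\kappa}$ by \eqref{w1}.

Let $h=h_1+h_2$ and $W_1=W[\mu,g+h]$. By Lemma \ref{lemK}, modulo $\cY^{a+\kappa}$,
\begin{equation}\label{defect}
\cE(W_1)\equiv F+\partial_\sigma h-\partial_x\cK h\equiv-\partial_x(G+\cL h_2)=-\theta\lambda^{-1}Q''(y),
\end{equation}
where $\theta=\|Q'\|_{L^2}^{-2}(G,Q')=\cO(\sigma^{-a})$.

\smallskip\emph{Step 2. The obstruction $\theta$ is of higher order.} By Lemma \ref{lemfirst}(3), $\cH_1:=\cH[\mu,g+h]=\cO(\sigma^{-a})$. Since $(E'(u),\partial_xE'(u))=0$, we have
\[
\cH_1'=(E'(W_1),\cE(W_1))-(E'(f),\cE(f)).
\]
We know that $W_1-Q_\lambda=\cO(\omega)$, $Q_\lambda=\cO(\ell^{-1/2}\omega)$ and $\delta\ge\ell$. So \eqref{nO} gives
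\[
\lambda E'(W_1)=-Q(y)+\cO(\ell^{1/4}\omega).
\]
Using \eqref{defect}, \eqref{f1} and $\int\omega\varpi\lesssim1$, we obtain
\[
\lambda\cH_1'=-\theta\|Q'\|_{L^2}^2+\cO(\sigma^{-a-\kappa}).
\]
The left-hand side is $\cO(L^{-1}\sigma^{-a})$. Hence $\theta=\cO(\sigma^{-a-\kappa})$, and $\cE(W_1)\in\cY^{a+\kappa}$.

\smallskip\emph{Step 3. Correction of the scale.} Let $\tilde\mu=-2I^{-2}\int_\sigma^\infty\cH_1$. Then $\tilde\mu=\cO(\sigma^{1-a})$ and $\frac12I^2\tilde\mu'=\cH_1$. By \eqref{defR} and Lemma \ref{lemfirst}(4), the pair $(\mu+\tilde\mu,g+h)$ satisfies $(\mathrm P_{a+\kappa})$.

\smallskip\emph{Step 4. Summation.} We have obtained pairs $(\mu_j,g_j)$, $j\ge1$, satisfying $(\mathrm P_{a_j})$ with $a_j=a_0+j\kappa$. Their increments are $\cO(\sigma^{1-a_j})$ and elements of $\cX^{a_j}$ respectively. Multiply the $j$-th increments by $1-\chi(\sigma/\sigma_j)$, with $\sigma_j$ increasing fast enough, and sum as in Borel's lemma. This gives $(\mu,g)$ with $\mu-\mu_j=\cO(\sigma^{1-a_j})$ and $g-g_j\in\cX^{a_j}$ for every $j$.

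If $h\in\cX^a$, then $\partial_\sigma h=\sigma^{-1}(Z-x\partial_x)h=\cO(\sigma^{-a}\ell^{-1}\omega)$. By Lemmas \ref{lemK} and \ref{lemfirst}(4), it follows that $\cE(W[\mu,g])=\cO(\sigma^{-a_j}\ell^{-1}\omega)$ for every $j$. This proves the proposition.
\end{proof}

\section{Energy estimates}\label{S4}

We fix $\mu$ and $W$ as in Proposition \ref{approx}. The rescaled time $s$ is defined by $ds=d\sigma/\lambda=dt/\lambda^{3/2}$, normalized so that $s\approx L$. It is assumed large throughout. With $b=-\lambda_s/\lambda=-\lambda'(\sigma)$, we have, since $p>2$,
\begin{equation}\label{b}
|b|+s|b_s|+\lambda^{3/2}|\log\lambda|\lesssim s^{-1}.
\end{equation}

\subsection{The linearized flow in the energy space}
In this subsection, a function $\phi(t,x)$ is replaced by $\mu\phi(t,\sigma+\lambda y)$, which keeps the same name. Norms and scalar products are taken in $y$. The operators $\lambda^{3/2}\partial_t$ and $\mu\,m(D)$ become
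\[
D_s=\partial_s+b\Lambda-\partial_y,\qquad m_\lambda=|D|^{1/2}+r_\lambda(D),\quad\text{where }r_\lambda(\xi)=\lambda^{1/2}r(\xi/\lambda).
\]
We have $\frac d{ds}(\phi_1,\phi_2)=(D_s\phi_1,\phi_2)+(\phi_1,D_s\phi_2)$. The linearization of \eqref{eq} at $W$ is
\[
\cA=D_s-\partial_y(m_\lambda-2W).
\]

\begin{proposition}\label{linear}
There is $C_0>0$ with the following property. If $w$ is $C^1$ with values in $H^\infty$ in the original variables, $\cA w=F$ on $[s_1,s_2]$, and $w(s_2)=0$, then
\[
\|w(s_1)\|_{H^{1/4}}\lesssim\int_{s_1}^{s_2}s^{C_0}\|F(s)\|_{H^{1/4}}\,ds .
\]
\end{proposition}

\begin{proof}
Let $V=W-f$. In the central zone, where $|y|\lesssim s$, the estimates of Section \ref{S3} become
\begin{equation}\label{W1}
|(s\partial_s)^j\partial_y^k(V-Q)|\lesssim s^{-1}\jp y^{-k},\qquad|(s\partial_s)^j\partial_y^kf|\lesssim s^{-1-k}.
\end{equation}
For $|y|\ge\epsilon s$, with $\epsilon>0$ fixed, the functions $W$, $\partial_xW$ and $\partial_tW$ are bounded in the original variables. So by \eqref{b},
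\begin{equation}\label{W2}
|W|\lesssim\lambda^{1/2},\qquad|W_y|+|D_sW|\lesssim s^{-1}\qquad\text{for }|y|\ge\epsilon s .
\end{equation}
We use the weight $\Omega=s^{-1}\jp{y/s}^{-3/2}$. It satisfies $\|\Omega\|_{L^1}\lesssim1$, $\|\Omega\|_{L^2}\lesssim s^{-1/2}$ and $\|\Omega\|_{L^\infty}\le s^{-1}$.

\smallskip\emph{Step 1. The translation mode.} Let $\tilde V=\chi_0V$ and $Y=\tilde V_y$. By \eqref{W1}, $|\tilde V-Q|\lesssim\Omega$. We claim that
\begin{equation}\label{eqV}
D_s\tilde V=(m_\lambda-2W)Y+H,\qquad H=-2f_y\tilde V+H_0,\qquad|\partial_y^kH_0|\lesssim s^{-1-k}\Omega .
\end{equation}
Indeed, $D_sV=\partial_y(m_\lambda V-V^2-2fV)+e$, where $e$ and its derivatives in $y$ are smaller than any power of $s$. Hence
\[
H_0=[\chi_0,\partial_ym_\lambda]V+\chi_0e+\big\{\lambda(\partial_\sigma\chi_0)V-\chi_0\partial_y(V^2+2fV)+2WY+2f_y\tilde V\big\}.
\]
The expression in braces vanishes where $\chi_0=1$, and it satisfies the claimed bound by \eqref{W1}. The commutator is
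\[
\chi_0\,\partial_ym_\lambda\big((1-\chi_0)V\big)-(1-\chi_0)\,\partial_ym_\lambda\tilde V .
\]
We apply Lemma \ref{mult} to the symbols $\xi|\xi|^{1/2}$ and $\xi r_\lambda$, which have orders $\frac32$ and $1$ uniformly in $\lambda$. For the first term, the weight is $s^{-1}\omega$ and the scale is $\lambda^{-1}\min(\jp x,\sigma+|x-\sigma|)$, which is comparable to $s$ on the support of $\chi_0$. For the second term, the scale is $\jp y$ and the weight is $\jp y^{-3/2}+\Omega$, whose maximal function is $O(\jp y^{-1})$. In both cases, the $k$-th derivative is $O((s+|y|)^{-2-k})$. This proves \eqref{eqV}.

Since $\partial_yD_s=D_s\partial_y+b\partial_y$, we deduce that $\cA Y=-bY+H_y$. By \eqref{W1},
\begin{equation}\label{eqY}
|H|\lesssim s^{-1}\Omega,\qquad H_y=-2f_y(s,0)Y+G,\qquad|G|+|G_y|\lesssim s^{-2}\Omega .
\end{equation}

\smallskip\emph{Step 2. Decomposition.} Since $(Y,Q')=\|Q'\|_{L^2}^2+O(s^{-1})$, we can write
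\[
w=\alpha_1Y+\eta,\qquad\eta=\alpha_2\Lambda Q+\vare,\qquad(\vare,Q')=(\vare,\Lambda Q)=0 .
\]
Let $K=(w,\tilde V)=(\eta,\tilde V)$ and
\[
\cN^2=\|\vare\|_{H^{1/4}}^2+sK^2+s^{-1}\alpha_2^2+s^{-3}\alpha_1^2 .
\]
For any function $\Gamma$,
\begin{equation}\label{test}
|(\Gamma,\eta)|\lesssim\big(\|\Gamma\|_{L^2}+s^{1/2}|(\Gamma,\Lambda Q)|\big)\cN .
\end{equation}
In particular, $|(\Gamma,\eta)|\lesssim s^{-1/2}\cN$ if $|\Gamma|\lesssim\Omega$. The bound $|\tilde V-Q|\lesssim\Omega$ gives
\begin{equation}\label{Qeta}
|(Q,\vare)|=|(Q,\eta)|\lesssim|K|+s^{-1/2}\|\vare\|_{L^2}+s^{-1}|\alpha_2|\lesssim s^{-1/2}\cN .
\end{equation}

By \eqref{eqY}, the equation of $\eta$ is
\begin{equation}\label{eqeta}
\cA\eta=-\alpha_3Y-\alpha_1G+F,\qquad\alpha_3=\dot\alpha_1-(b+2f_y(s,0))\alpha_1 ,
\end{equation}
where the dot denotes $d/ds$. Take the scalar product with $Q'$ and use $(\eta,Q')=0$. This gives $|\alpha_3|\lesssim\|\eta\|_{L^2}+s^{-5/2}|\alpha_1|+\|F\|_{L^2}$, and so
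\begin{equation}\label{alpha}
|\alpha_3|+|\dot\alpha_1|\lesssim s^{1/2}\cN+\|F\|_{L^2}.
\end{equation}

By \eqref{eqV}, $\dot K=(F,\tilde V)+(w,H)$. By \eqref{eqY} and $(\tilde V,Y)=0$, we have $(Y,H)=-(\tilde V,G)=O(s^{-3})$. Using \eqref{test} for $(\eta,H)$, we obtain
\begin{equation}\label{Kdot}
|\dot K|\lesssim s^{-3/2}\cN+\|F\|_{L^2}.
\end{equation}

\smallskip\emph{Step 3. The virial-energy functional.} For a small constant $\epsilon_1>0$, set
\[
\psi=-by\,\chi\Big(\frac y{\epsilon_1s}\Big),\qquad\bM=m_\lambda+1-2W+\psi .
\]
We have $[D_s,m_\lambda]=-\frac b2m_\lambda$ and $[D_s,W]=D_sW-\frac b2W$. Integrating by parts, we find
\begin{equation}\label{dF}
\frac d{ds}(\bM\eta,\eta)=(\bB\eta,\eta)+2(\bM\eta,\cA\eta),\qquad\bB=-\frac b2m_\lambda+[\psi,\partial_ym_\lambda]+R,
\end{equation}
where
\[
R=-2D_sW+bW-2(1+\psi)W_y+2\psi_yW+\psi_s+(by-1)\psi_y .
\]
For $|y|\le\epsilon_1s$ we have $\psi=-by$, and therefore $R=b(1-2W)-2W_s-(b_s+b^2)y$. With \eqref{W1} and \eqref{W2}, this gives, for all $y$,
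\begin{equation}\label{R}
|W-Q|+|\psi|+s\,|R-b(1-2Q)|\lesssim\min(1,\jp y/s).
\end{equation}
Let $\tilde\psi=\psi+by$. Since $[-by,\partial_ym_\lambda]=b\,(\xi m_\lambda)'(D)$, we have
\begin{equation}\label{BL}
\bB-b\cL=b\big(\tfrac12r_\lambda+\xi r_\lambda'\big)(D)+[\tilde\psi,\partial_ym_\lambda]+\big(R-b(1-2Q)\big).
\end{equation}
The role of $\psi$ is precisely to make the main part of $\bB$ a multiple of $\cL$.

We call a family of symmetric operators $\bT(s)$ \emph{tame} if it is bounded from $H^{1/4}$ to $H^{-1/4}$ uniformly in $s$, and if
\[
\|\bT\Lambda Q\|_{L^2}\lesssim s^{-1/2},\qquad|(\bT\Lambda Q,\Lambda Q)|\lesssim s^{-1}.
\]
In that case, $|(\bT\eta,\eta)|\lesssim\cN^2$. The following families are tame.
\begin{itemize}
\item Multiplication by a function bounded by $\min(1,\jp y/s)$. This follows from $|\Lambda Q|\lesssim\jp y^{-3/2}$.
\item A real even Fourier multiplier bounded by $\lambda^{1/2}\jp{\xi/\lambda}^{-1}$. Since $\Lambda Q\in L^1\cap L^2$, the two quantities are $O(\lambda)$ and $O(\lambda^{3/2}|\log\lambda|)$, and \eqref{b} applies.
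\item The operator $s[\tilde\psi,\partial_ym_\lambda]$. To see this, let $n=\xi m_\lambda$. Then $|n'|\lesssim\jp\xi^{1/2}$, so
\[
|n(\xi)-n(\xi')|\lesssim|\xi-\xi'|\jp{\xi-\xi'}\jp\xi^{1/4}\jp{\xi'}^{1/4}.
\]
Since $\int|\xi|\jp\xi|\hat\psi|\,d\xi\lesssim s^{-1}$, both $s[\psi,\partial_ym_\lambda]$ and $sb\,n'(D)$ are bounded from $H^{1/4}$ to $H^{-1/4}$. Next, $\tilde\psi$ is $O(|y|/s)$ and is supported in $|y|\ge\epsilon_1s$. By Lemma \ref{mult}, $|\partial_ym_\lambda\Lambda Q|\lesssim\jp y^{-2}$. So $s\tilde\psi\,\partial_ym_\lambda\Lambda Q$ is $O(s^{-1/2})$ in $L^2$, and its scalar product with $\Lambda Q$ is $O(s^{-3/2})$. Finally, $\|s\,\partial_ym_\lambda(\tilde\psi\Lambda Q)\|_{L^2}\lesssim s\|\partial_y(\tilde\psi\Lambda Q)\|_{H^1}\lesssim s^{-1}$.
\end{itemize}
By \eqref{R} and \eqref{BL}, the families $\bM-\cL$, $\bM-\psi-\cL$ and $s(\bB-b\cL)$ are tame. Moreover,
\begin{equation}\label{Leta}
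(\cL\eta,\eta)=(\cL\vare,\vare)-\alpha_2(Q,\vare),
\end{equation}
which is $O(\cN^2)$ by \eqref{Qeta}. Hence $|(\bM\eta,\eta)|\lesssim\cN^2$ and $|(\bB\eta,\eta)|\lesssim s^{-1}\cN^2$.

It remains to insert \eqref{eqeta} into \eqref{dF}. By \eqref{eqV}, \eqref{W1} and \eqref{eqY},
\[
\bM Y=\tilde V_s+\tfrac b2\tilde V+\tilde\psi Y-H=\tfrac b2Q+O(s^{-1}\Omega).
\]
So $|(\bM\eta,Y)|\lesssim s^{-3/2}\cN$, by \eqref{test} and \eqref{Qeta}. Since $\bM\Lambda Q=-\frac12Q+O_{L^2}(s^{-1/2})$, \eqref{eqY} gives
\[
|(\bM\eta,G)|\lesssim s^{-5/2}\|\vare\|_{H^{1/4}}+s^{-3}|\alpha_2|\lesssim s^{-5/2}\cN .
\]
Together with \eqref{alpha}, these bounds yield
\begin{equation}\label{Fdot}
\Big|\frac d{ds}(\bM\eta,\eta)\Big|\lesssim s^{-1}\cN^2+s^{1/2}\cN\|F\|_{H^{1/4}} .
\end{equation}

We now prove a lower bound. The norm of $\bM-\cL$ on $L^2$ is $O(\epsilon_1+\lambda^{1/2})$. We fix $\epsilon_1$ small. Then \eqref{Leta}, \eqref{coer}, \eqref{Qeta}, the tameness of $\bM-\cL$ and Young's inequality give, for large $s$,
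\begin{equation}\label{Fcoer}
(\bM\eta,\eta)\ge c_1\|\vare\|_{H^{1/4}}^2-C_1\big(sK^2+s^{-1}\alpha_2^2\big),\qquad c_1>0 .
\end{equation}

\smallskip\emph{Step 4. The scaling mode.} For a small constant $\epsilon_2>0$, let
\[
\tilde\rho=\rho(y)\,\chi\Big(\frac y{\epsilon_2s}\Big),\qquad J=(\eta,\tilde\rho).
\]
As $s\to\infty$, $(\Lambda Q,\tilde\rho)\to(\Lambda Q,\rho)=I^2/8>0$. Also $\|\tilde\rho\|_{L^2}^2\le C\epsilon_2s$. So for large $s$,
\begin{equation}\label{J}
s^{-1}\alpha_2^2\le C_2\big(s^{-1}J^2+\epsilon_2\|\vare\|_{L^2}^2\big),\qquad|J|\lesssim s^{1/2}\cN ,
\end{equation}
with $C_2$ independent of $\epsilon_2$. We fix $\epsilon_2$ so that $(C_1+1)C_2\epsilon_2\le c_1/2$.

By \eqref{eqeta},
\[
\dot J=\big(\eta,\ \tilde\rho_s+b\Lambda\tilde\rho-(\bM-\psi)\tilde\rho_y\big)+(-\alpha_3Y-\alpha_1G+F,\ \tilde\rho).
\]
We have $|\tilde\rho_s+b\Lambda\tilde\rho|\lesssim\Omega$, and $\tilde\rho_y=\Lambda Q+\varrho$ with $|\varrho|+|\varrho_y|\lesssim\Omega$. Since $\bM-\psi-\cL$ is tame and symmetric,
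\[
(\bM-\psi)\tilde\rho_y=-\tfrac12Q+\Gamma,\qquad\|\Gamma\|_{L^2}\lesssim s^{-1/2},\qquad|(\Gamma,\Lambda Q)|\lesssim s^{-1}.
\]
By \eqref{test} and \eqref{Qeta}, the first term of $\dot J$ is $O(s^{-1/2}\cN)$. Next, $(Y,\tilde\rho)=-(\tilde V,\tilde\rho_y)=O(s^{-1})$ because $(Q,\Lambda Q)=0$. Also $(G,\tilde\rho)=O(s^{-2})$. Using \eqref{alpha}, we obtain
\begin{equation}\label{Jdot}
|\dot J|\lesssim s^{-1/2}\cN+s^{1/2}\|F\|_{L^2}.
\end{equation}

\smallskip\emph{Step 5. Conclusion.} For a large constant $C_3$, set
\[
\cG=(\bM\eta,\eta)+C_3\big(sK^2+s^{-1}J^2\big)+s^{-3}\alpha_1^2 .
\]
By \eqref{Fcoer} and \eqref{J}, $\cG\approx\cN^2$. By \eqref{alpha}, \eqref{Kdot}, \eqref{Fdot} and \eqref{Jdot},
\[
|\dot\cG|\lesssim s^{-1}\cG+s^{1/2}\cG^{1/2}\|F\|_{H^{1/4}} .
\]
Since $\cG(s_2)=0$, Gronwall's lemma gives
\[
\cG(s_1)^{1/2}\lesssim\int_{s_1}^{s_2}(s/s_1)^Cs^{1/2}\|F\|_{H^{1/4}}\,ds .
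\]
The proposition follows, because $\|w\|_{H^{1/4}}\lesssim s^{3/2}\cN$.
\end{proof}

\subsection{Higher order Sobolev norms}
We return to the variables $(t,x)$. Let $e=\mu^{-1}\cE(W)$. If $u=W+w$ solves \eqref{eq}, then
\begin{equation}\label{eqw}
\partial_tw=\partial_x\big(m(D)w-2Ww-w^2\big)-e .
\end{equation}
By Section \ref{S3}, $\|\partial_tW\|_{L^\infty}$ and each norm $\|W\|_{H^j}$ are bounded by powers of $s$.

\begin{proposition}\label{high}
For each integer $k\ge2$, there is $C_k>0$ with the following property. If $w\in C([t_1,t_2],H^\infty)$ solves \eqref{eqw}, $w(t_2)=0$, and $\|w\|_{H^2}\le1$ on $[t_1,t_2]$, then
\[
\|w(t_1)\|_{H^k}\lesssim_k\sup_{[t_1,t_2]}s^{C_k}\big(\|w\|_{L^2}+\|e\|_{H^k}\big).
\]
\end{proposition}

\begin{proof}
Below, $C$ denotes exponents depending on $k$. Let $w_k=\partial_x^kw$ and $v=\jp D^{-1/4}w_k$. We write $\mathrm{Err}$ for any quantity bounded by a constant times
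\[
\|w\|_{H^k}^2+s^C\|w\|_{H^k}\big(\|w\|_{H^{k-1/4}}+\|e\|_{H^k}\big).
\]
Recall the standard estimate $\|\partial_x^{k+1}(w^2)-2w\partial_xw_k\|_{L^2}\lesssim\|w_x\|_{L^\infty}\|w\|_{H^k}$. Together with integration by parts, it gives
\begin{equation}\label{wk}
\frac d{dt}\int w_k^2=-(4k+2)\int W_xw_k^2+\mathrm{Err}.
\end{equation}

We cancel the first term on the right by a correction of lower order. Since $|\jp\xi^{-1/4}-\jp{\xi'}^{-1/4}|\,|\xi'|\lesssim|\xi-\xi'|$, we have
\[
\big\|[\jp D^{-1/4},u]\partial_xw_k\big\|_{L^2}\lesssim\|u\|_{H^2}\|w_k\|_{L^2}.
\]
Therefore,
\[
\partial_tv=\partial_xm(D)v-2u\,v_x+O_{L^2}\big(s^C\|w\|_{H^k}+\|e\|_{H^k}\big).
\]
Integrating by parts in the term containing $u\,v_x$, we get
\[
\frac d{dt}\int Wv^2=\big([W,\partial_xm(D)]v,v\big)+\mathrm{Err}.
\]
The symbol $n=\xi m$ satisfies $n'=\frac32\jp\xi^{1/2}+O(1)$. Hence
\[
\frac{n(\xi)-n(\xi')}{\jp\xi^{1/4}\jp{\xi'}^{1/4}}=\frac32(\xi-\xi')+O\big(\jp{\xi-\xi'}^3\jp{\xi'}^{-1/4}\big).
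\]
By Plancherel's theorem, it follows that
\[
\big([W,\partial_xm(D)]v,v\big)=-\frac32\int W_xw_k^2+O\big(\|W\|_{H^4}\|w_k\|_{L^2}\|v\|_{L^2}\big).
\]
Combining this with \eqref{wk}, we see that
\[
\mathcal I_k=\int w_k^2-\frac23(4k+2)\int Wv^2\qquad\text{satisfies}\qquad\frac d{dt}\mathcal I_k=\mathrm{Err}.
\]
By interpolation and Young's inequality,
\[
|\mathrm{Err}|\lesssim\|w\|_{H^k}^2+s^C\big(\|w\|_{L^2}^2+\|e\|_{H^k}^2\big),\qquad
\|w\|_{H^k}^2\lesssim|\mathcal I_k|+s^C\|w\|_{L^2}^2 .
\]
The interval $[t_1,t_2]$ has length at most $1$, so Gronwall's lemma concludes the proof.
\end{proof}

\section{Construction of blowing up solutions}\label{S5}

\begin{proposition}\label{exact}
There exist $t_0<0$ and a solution $u\in C([t_0,0),H^\infty)$ of \eqref{eq} such that
\[
\|u(t)-W(t)\|_{H^k}\lesssim_{k,N}s^{-N}\qquad\text{for all }k,N .
\]
\end{proposition}

\begin{proof}
Let $t_n\uparrow0$. Let $u_n$ be the solution of \eqref{eq} with $u_n(t_n)=W(t_n)$, and set $w=u_n-W$. Suppose that, on some interval $[t^*,t_n]$ with $t^*$ close to $0$,
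\begin{equation}\label{BS}
\|w\|_{H^2}\le\min(1,C's^{-N}).
\end{equation}
We apply Proposition \ref{linear} to \eqref{eqw}, with the source term $-\partial_x(w^2)-e$. Passing between the original and the rescaled norms costs a fixed power of $s$. By Proposition \ref{approx}, $e$ is smaller than any power of $s$ in every $H^k$. We then apply Proposition \ref{high} with $k=2$. We obtain an exponent $C_*$, independent of $N$, $C'$ and $n$, such that for $N\ge C_*$,
\begin{equation}\label{improved}
\|w\|_{H^2}\le C(N,C')\,s^{C_*-2N}\qquad\text{on }[t^*,t_n].
\end{equation}

Take $N=C_*+1$ and $C'=1$. Choose $t_0<0$ so close to $0$ that $C(N,1)s^{-1}\le\frac12$ on $[t_0,0)$. Then \eqref{improved} strictly improves \eqref{BS}. By continuity and the local theory, $u_n$ exists on $[t_0,t_n]$ and satisfies \eqref{BS} there.

Each further application of \eqref{improved} replaces $N$ by $2N-C_*\geq N+1$. So $\|w\|_{H^2}\lesssim_Ns^{-N}$ for every $N$, uniformly in $n$. By Proposition \ref{high}, the same is true in every $H^k$.

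On compact subintervals of $[t_0,0)$, the functions $u_n$ and $\partial_tu_n$ are therefore bounded in every $H^k$. A subsequence converges locally uniformly in $(t,x)$, and weakly in every $H^k$ for each $t$. The limit $u$ solves \eqref{eq} and satisfies the same bounds. By the equation, it is continuous in time with values in $H^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Let $u$ be given by Proposition \ref{exact}. Then $u=Q_\lambda+u^*+\tilde\vare$, with
\[
\tilde\vare=(f-u^*)+(g_\mu+g)+(u-W).
\]
As $t\uparrow0$, the first and last terms tend to $0$ in every $H^k$. The middle term $\bg$ belongs to $\cX^{a_0}$, so it tends to $0$ in $L^\infty$. By \eqref{nO},
\[
\|\bg\|_{H^{1/4}}^2\lesssim\sigma^{-2a_0}\int\omega^2(1+\delta^{-1/2})\,dx\lesssim\sigma^{1-2a_0}\to0 .
\]

Since $\mu\sim\sigma^{-p/2}$ and $\frac p2-1=\frac2{\nu-2}$, we have
\[
-t=\tau(\sigma)\sim\frac{\nu-2}2\,\sigma^{-\frac2{\nu-2}} .
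\]
This gives the stated asymptotics of $\sigma$ and of $\lambda\sim\sigma^{-p}$. The rates for the norms of $u$ follow.

As $Q_\lambda$ converges weakly to $0$ in $L^2$, conservation of mass gives $M(u)=M(Q)+M(u^*)$. By \eqref{defR} and Lemma \ref{lemfirst}(2), $E(W)-E(f)\to0$. Moreover, $E(f)\to E(u^*)$ and $E(u)-E(W)\to0$. So $E(u)=E(u^*)$. We finish by translating time, with $T=-t_0$.
\end{proof}

\appendix
\section{Pointwise estimates for nonlocal operators}\label{app}

\begin{proof}[Proof of Lemma \ref{mult}]
Write $n=\sum_Nn_N$, where $N\in2^{\mathbb Z}$ and $n_N$ is supported in $|\xi|\approx N$. For every $J$, the kernel of $\partial^kn_N(D)$ is $O(N^{1+\gamma+k}\jp{Nx}^{-J})$. Fix $x$ and let $\delta=\delta(x)$.

If $N\le1/\delta$, the kernel bound gives $|\partial^kn_N(D)\phi(x)|\lesssim N^{\gamma+k}\Theta^*(x)$.

If $N>1/\delta$, use a cut-off at scale $\delta$ to write $\phi=\phi_1+\phi_2$, with $\phi_1$ supported in $|x'-x|\le\delta/2$ and $\phi_2=0$ for $|x'-x|\le\delta/4$. For $\phi_1$, divide the symbol by $(i\xi)^J$ and use $|\partial^J\phi_1|\lesssim\Theta(x)\delta^{-J}$. For $\phi_2$, use the decay of the kernel. In both cases, the contribution is $O(N^{\gamma+k}(N\delta)^{-J}\Theta^*(x))$.

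Since $\gamma>0$, we can sum over $N$, taking $J>\gamma+k$. The absolutely convergent sum also serves as the definition of $n(D)\phi$ when $\phi$ does not decay.
\end{proof}

\begin{proof}[End of the proof of Lemma \ref{lemL}]
Let $T_0=(1+|D|^{1/2})^{-1}$. Its symbol is $O(|\xi|^{-1/2})$, together with all its derivatives with respect to $\xi\partial_\xi$, and the symbol of $1-T_0$ has order $\frac12$. By dyadic decomposition, the kernel $\Gamma_0$ of $T_0$ satisfies
\[
|\Gamma_0(y)|\lesssim|y|^{-1/2},\qquad|\Gamma_0^{(k)}(y)|\lesssim|y|^{-3/2-k}\quad(y\ne0).
\]
In particular, $\Gamma_0\in L^1$. For smooth $\phi\in L^1$ and $|y|\ge1$, we split $\phi$ with a cut-off adapted to $|y'-y|\le|y|/2$, and we obtain
\begin{equation}\label{T0}
|\partial^kT_0\phi(y)|\lesssim\sum_{j\le k}|y|^{j-k}\sup_{|y'|\ge|y|/2}|\phi^{(j)}(y')|+|y|^{-3/2-k}\|\phi\|_{L^1}.
\end{equation}

We apply this to $Q=T_0(Q^2)$. Suppose that $|Q^{(j)}|\lesssim\jp y^{-3/2-j}$ for $j<k$, and that $|Q^{(k)}|\lesssim\jp y^{-\gamma}$ for some $\gamma\ge0$. Then \eqref{T0} improves $\gamma$ to $\min(\gamma+\frac32,k+\frac32)$. Starting from $\gamma=0$ and arguing by induction on $k$, we get $Q\in\cS_{3/2}$.

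We now prove (3). Subtracting a multiple of $Q'$, we may assume that $G\in\cS_\gamma$ satisfies $(G,Q')=0$. By Lemma \ref{mult}, $T_0G\in\cS_\gamma$, and so $\phi=2Q\,T_0G\in\cS_{3/2}$. Since $T_0(2QQ')=Q'$, we have $(\phi,Q')=(G,Q')=0$.

The essential spectrum of $\cL$ is $[1,\infty)$ and its kernel is $\RR Q'$. So there is a unique $h\in H^{1/2}$ with $\cL h=\phi$ and $h\perp Q'$. From $h=T_0(\phi+2Qh)$ we get $h\in H^\infty$. The same induction as above, based on \eqref{T0}, then gives $h\in\cS_{3/2}$, with seminorms controlled by those of $G$. We set $\cL^{-1}G=T_0G+h$. Then $\cL\cL^{-1}G=G-2Q\,T_0G+\phi=G$.
\end{proof}

\end{document}
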